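\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\sE{{\cal E}}
\newcommand\sG{{\cal G}}
\newcommand\sL{{\cal L}}
\newcommand\sM{{\cal M}}
\newcommand\sO{{\cal O}}
\newcommand\sC{{\cal C}}
\newcommand\sX{{\cal X}}
\newcommand\bP{{\mathbb P}}
\newcommand\fm{{\mathfrak m}}
\newcommand\Spec{\mathop{\rm Spec}\nolimits}
\newcommand\Frac{\mathop{\rm Frac}\nolimits}
\newcommand\qed{{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}}
\newcommand\proof{{\noindent\bf Proof.\ }}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{\bf Finite determinacy of rational points and \\
Tsen theorems over formal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
We prove that the existence of a rational section of a separably rationally
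connected fibration over a two-dimensional complete regular local ring depends
only on the ring and the fibration modulo a fixed power of the discriminant.
The exponent does not depend on the ring, on its characteristic, or on the
section. Hence theorems of Tsen type for such fibrations pass from curves over
$k((x))$ to the field $k((x,y))$, and between characteristic $p$ and highly
ramified rings of characteristic $0$.
\end{quote}

\section{Introduction}

The subject of this paper is

\begin{problem}
Let $X$ be a rationally connected variety over the fraction field $K$ of a
complete local ring. Is the existence of a $K$-point determined by the equations
of $X$ modulo a fixed power of their discriminant?
\end{problem}

The theorem of Tsen and its generalizations [La52], [CPP01], [GHS03], [dJS03]
need an algebraic base. They do not apply to equations whose coefficients are
transcendental power series in two variables, and the question of what remains
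true over $k((x,y))$ goes back to Lang [La52]. A positive answer to Problem 1.1
allows one to replace such coefficients by algebraic ones.

Over a discrete valuation ring the answer is Hensel's lemma. In dimension two a
solution has a base point, and the precision required by Hensel's lemma grows
with the depth of this base point, over which there is no control. We show that
rational curves in the fibers remove this dependence.

\subsection{Finite determinacy}

We write SRC for ``smooth, projective and geometrically separably rationally
connected''. In characteristic $0$ this includes all smooth Fano varieties.

Fix a Noetherian ring $B$, an element $\Delta\in B$ and a system of forms
$f=(f_1,\dots,f_r)$ in $B[X_1,\dots,X_N]$. Assume that
$$
\sX=\{f=0\}\subset\bP^{N-1}_B
$$
is smooth over $\Spec B[1/\Delta]$, with SRC fibers there. For a homomorphism
$\alpha$ from $B$ to a domain with fraction field $K$, let $X_\alpha$ be the
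induced $K$-scheme.

\begin{theorem}
There is an integer $c\geq2$, depending only on $(B,\Delta,f)$, with the
following property. For $i=1,2$ let $R_i$ be a complete regular local ring of
dimension two with fraction field $K_i$, and let $\alpha_i\colon B\to R_i$ be a
homomorphism such that $\delta_i=\alpha_i(\Delta)$ is neither zero nor a unit.
Assume that there is an isomorphism of $B$-algebras
$$
R_1/\delta_1^cR_1\cong R_2/\delta_2^cR_2 .
$$
Then $X_{\alpha_1}(K_1)\neq\emptyset$ if and only if
$X_{\alpha_2}(K_2)\neq\emptyset$.
\end{theorem}

There is no hypothesis on the residue field or on the fibers over $\Delta=0$,
and $K_1$ and $K_2$ may have different characteristics. A congruence modulo a
power of the maximal ideal would not suffice. Indeed, if $k$ has characteristic
$\neq2$, the conic $W^2=xU^2+aV^2$ over $k((x,y))$ has a point for $a=y^2$. For
$a=y^2-x^{2n}$ it has none, as one sees along the divisor $y=x^n$.

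\subsection{Tsen theorems}

\begin{theorem}
Let $k$ be any field, $T$ a $k$-scheme of finite type, and ${\cal Y}\to T$ a
smooth projective morphism with SRC fibers. Assume that ${\cal Y}(L)\to T(L)$ is
surjective for every finite extension $L$ of $k((x))(y)$. Then
${\cal Y}(K)\to T(K)$ is surjective for every finite separable extension $K$ of
$k((x,y))$.
\end{theorem}

No bound on the height of the $L$-points is required. For example, if $k$ is
algebraically closed, then by [La52] and [Gr66] the hypothesis holds for the
family of SRC complete intersections of multidegree $(d_j)$ in $\bP^{N-1}$ with
$\sum d_j^2<N$. The theorem of Graber, Harris, Starr and de Jong takes the
following form.

\begin{corollary}
Let $O$ be a complete discrete valuation ring with uniformizer $\pi$, and let
$X$ be an SRC variety over $\Frac O[[y]]$ with good SRC reduction at the prime
$(\pi)$. Then $X$ has a point over $\Frac O'[[y]]$, where $O'$ is the ring of
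integers of some finite extension of $\Frac O$. Over $k((x,y))$ the hypothesis
on the reduction always holds for $O=k[[x']]$ with a suitable regular parameter
$x'$.
\end{corollary}

Using two different rings in Theorem 1.2 we obtain

\begin{corollary}
Let $B$ be a polynomial ring over ${\mathbb Z}$, let $c$ be as in Theorem 1.2,
and let $k$ be a perfect field of characteristic $p$. Consider homomorphisms
$\alpha\colon B\to R$ for which $\delta=\alpha(\Delta)$ is a non-zero non-unit.
The following are equivalent:
\begin{enumerate}
\item $X_\alpha$ has a rational point whenever $R=k[[x,y]]$;
\item $X_\alpha$ has a rational point whenever $R$ is a two-dimensional complete
regular local ring of characteristic $0$ with residue field $k$, and
$p\in\delta^cR$.
\end{enumerate}
\end{corollary}

Theorem 1.2 is a two-dimensional counterpart, for SRC varieties, of Greenberg's
theorem [Gr66] and of the theory of close local fields of Krasner and Deligne
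[De84]. Earlier work on rational points over $k((x,y))$ concerns mainly
quadratic forms, Brauer classes and homogeneous spaces, see [COP02]. Gabber's
algebraization theorem [ILO14, Exp.\ V] concerns the rings themselves. The
difficulty here is that the fibers vary in moduli.

The ingredients of the proof have well-known sources. Attaching rational curves
in order to kill an $H^1$ is the method of [KMM92] and [GHS03]; see [BS26] for
comb smoothing over a relative curve, and [DGX26] for approximation theorems over
complex curves. Rational curves over large fields come from [Ko99], our form of
Newton's method from [El73], and the patches resemble those of [HHK09]. What we
add is a bound on the loss of precision which is independent of the section and
of the ring.

The results have definite limits. We do not settle the conjecture that SRC
varieties over arbitrary $C_1$ fields have points, nor Lang's question for
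singular forms or for more than two variables. In mixed characteristic we cannot
algebraize a variety with bad reduction along $(\pi)$, which explains the
hypothesis in Corollary 1.4.

\subsection{Plan of the proof of Theorem 1.2}

We start from a $K_1$-point and proceed in three steps.

\begin{itemize}
\item We show that through every point of $\sX$ with values in a complete
discrete valuation ring there are rational curves whose tangent directions span
the tangent space, with degrees and denominators bounded once and for all
(Sec.\ 2).

\item We resolve the given point on a blow-up of $\Spec R_1$ and select finitely
many of these curves, which kill the obstruction group up to a bounded power of
$\delta_1$. Their number is not bounded, but this does not matter. The resulting
model can be copied over $R_2$ (Sec.\ 3).

\item We solve the equations over $R_2$ on each patch of this model, and glue
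the solutions by successive approximation, allowing them to move along the
selected curves (Sec.\ 4).
\end{itemize}

Theorem 1.3 and the corollaries are deduced in Sec.\ 5.

One tool is needed throughout. Let $P$ be a Noetherian ring and $g$ a column of
polynomials in $P[Z_1,\dots,Z_m]$, with Jacobian matrix $J$. Let $H\subset P[Z]$
be the ideal of all $u$ for which there is a matrix $M$ over $P[Z]$ with
$$
ug\equiv JMg \pmod{(g)^2}.
$$
It contains $(g)$. The condition says that multiplication by $u$ on $(g)/(g)^2$
factors through the differential. So by the Jacobian criterion $V(H)$ is the
locus where $\{g=0\}$ is not smooth over $P$. For a $P$-algebra $A$ and
$a\in A^m$, let $H(a)\subset A$ be the ideal generated by the values of $H$ at
$a$. If $A$ is $\delta$-adically complete, the property $\delta^h\in H(a)$
depends only on the $P$-algebra $A/\delta^{h+1}$ and on the images of $\delta$
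and $a$ in it.

\begin{lemma}
Assume that $\delta^h\in H(a)$.
\begin{enumerate}
\item If $g(a)=0$, there is a matrix $M$ over $A$ with
$J(a)MJ(a)=\delta^hJ(a)$.
\item Let $A$ be $\delta$-adically complete, $\delta$ a non-zero-divisor and
$\zeta\in A$. If $g(a)\equiv0\bmod\delta^n\zeta$ with $n>2h$, then $g$ has a
zero $a'\equiv a\bmod\delta^{n-h}\zeta$.
\end{enumerate}
\end{lemma}

\proof Taking an $A$-linear combination of elements of $H$, we get $u\in A[Z]$
with $u(a)=\delta^h$ and $ug\equiv JMg\bmod (g)^2$. Differentiating at a zero of
$g$ gives (1). For (2) put $a^+=a-\delta^{-h}M(a)g(a)$. By Taylor's formula
$g(a^+)$ is divisible by $\delta^{2n-2h}\zeta$, hence by $\delta^{n+1}\zeta$.
Since $a^+\equiv a\bmod\delta^{h+1}$, we still have $\delta^h\in H(a^+)$. Now
iterate. \qed

\section{Rational curves with bounded denominators}

In this section we carry out the first step.

Let $\sC=\Spec B[X]/(f)$ be the affine cone over $\sX$. From now on $J$ and $H$
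are the Jacobian matrix and the ideal attached to $f$ over $B$. The cone is
smooth where $\Delta X_i\neq0$, so $(\Delta X_i)^h\in H$ for all $i$ when $h$ is
large. In any $B$-algebra $A$ we write $\delta$ for the image of $\Delta$. Thus,
for large $h$,
\begin{equation}\label{cone}
\delta^h\in H(v)\quad\mbox{for every unimodular vector } v\in A^N .
\end{equation}

Let $v\in A^N$ be a zero of $f$. A {\it tooth of length $n$ at $v$} is a
polynomial
$$
\Phi(s)=v+Z_1s+\dots+Z_ns^n,\qquad Z_i\in A^N,
$$
with $f(\Phi(s))=0$. We allow $n=0$. Regarding $v$ as a parameter, we view this
condition as a system of equations in the $Z_i$ over the ring $B[X]/(f)$. Let
$\sM_n\to\sC$ be the scheme that it defines, and $H_n$ its ideal in the sense of
Sec.\ 1.3. We call the tooth {\it $h$-good} if $n\leq h$ and
$\delta^h\in H_n(\Phi)$.

Recall that a field $L$ is {\it large} if the $L$-points are dense in every
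irreducible $L$-variety which has a smooth $L$-point. A field with a non-trivial
henselian valuation is large [Po96].

\begin{lemma}
Let $L$ be a large field which is a $B[1/\Delta]$-algebra, and let
$v\in L^N\setminus\{0\}$ be a zero of $f$. Then there are $N$ teeth $\Phi_i$ at
$v$ such that $\sM_n\to\sC$ is smooth at each $\Phi_i$, and $v$ and the vectors
$\Phi_i'(0)$ span $\ker J(v)$.
\end{lemma}

\proof Put $X=\sX_L$; we may assume $\dim X>0$. By [Ko99, Theorem 1.4] there is
a very free morphism $\varphi\colon\bP^1_L\to X$ with $\varphi(0)=[v]$. That
theorem is stated for local fields, but its proof uses only largeness: one
attaches to a constant map the conjugates of a very free curve through $[v]$
defined over a separable extension, and the resulting comb is a smooth $L$-point
of a family of pointed maps whose general member is very free.

The scheme of very free maps with $\varphi(0)=[v]$ is smooth. The morphism
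$\varphi\mapsto\varphi'(0)$ from it to $T_{[v]}X=\ker J(v)/Lv$ is also smooth,
because $H^1(\varphi^*T_X(-2))=0$. By largeness the vectors $\varphi'(0)$, for
$\varphi$ defined over $L$, span $T_{[v]}X$.

Write such a $\varphi$, of degree $n$, as a tooth $\Phi$ of length $n$ at $v$.
Near $\Phi$ the morphism $\sM_n\to\sC$ is a base change of the evaluation
${\rm Hom}_B(\bP^1,\sX)\to\sX$ at $0$. The latter is smooth at free maps
[Ko96, II.1.7 and II.3.5]. \qed

\begin{proposition}
There is an integer $h$ with the following property. Let $\Lambda$ be a complete
discrete valuation ring which is a $B$-algebra, with $\delta$ a non-zero
non-unit, and let $v\in\Lambda^N$ be a unimodular zero of $f$. Then there are
$h$-good teeth $\Phi_1,\dots,\Phi_N$ at $v$ such that
$$
\delta^h\ker J(v)\subset\Lambda v+\sum_i\Lambda\Phi_i'(0).
$$
\end{proposition}

\proof For given $h$ the conclusion is a first-order statement about
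$(\Lambda,v)$, and it implies the conclusion for $h+1$. Suppose that for each
$h$ it fails for some $(\Lambda_h,v_h)$. Let $(\Lambda,v)$ be a non-principal
ultraproduct of these pairs. By \L o\'s's theorem the conclusion fails for
$(\Lambda,v)$ for every $h$.

Now $\Lambda$ is a henselian valuation ring. Put
${\mathfrak p}=\bigcap_n\delta^n\Lambda$, a prime ideal. Both
$V=\Lambda_{\mathfrak p}=\Lambda[1/\delta]$ and $\Lambda/{\mathfrak p}$ are
henselian valuation rings. The second is not a field, since $\delta$ is a
non-zero non-unit in it. Hence its fraction field $L$, which is the residue
field of $V$, is large.

Apply Lemma 2.1 over $L$. By smoothness and Hensel's lemma the teeth lift to
teeth $\Phi_i$ at $v$ over $V$, with $H_n(\Phi_i)=V$. Since $\sC$ is smooth over
$B$ along $v\in\sC(V)$, the formation of $\ker J(v)$ commutes with reduction
from $V$ to $L$. By Nakayama's lemma, $v$ and the $\Phi_i'(0)$ generate this
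kernel over $V$.

The substitution $s\mapsto\Delta s$ is an automorphism of $\sM_n$ over
$\sC[1/\Delta]$. So we may replace $\Phi_i(s)$ by $\Phi_i(\delta^js)$ with
$j\gg0$, and assume that the $\Phi_i$ have coefficients in $\Lambda$. Then
$H_n(\Phi_i)\subset\Lambda$ contains a power of $\delta$. The kernel of $J(v)$
over the valuation ring $\Lambda$ is a direct summand of $\Lambda^N$, hence
finitely generated. So a power of $\delta$ sends it into
$\Lambda v+\sum\Lambda\Phi_i'(0)$. Thus the conclusion holds for some $h$, a
contradiction. \qed

We fix $h\geq1$ satisfying (\ref{cone}) and Proposition 2.2, and set
\begin{equation}\label{const}
b=5h+1,\qquad a=b+h+1,\qquad c=a+b+2h .
\end{equation}
We shall prove Theorem 1.2 with this $c$.

\section{Construction of the special model}

By symmetry we may assume that $X_{\alpha_1}$ has a $K_1$-point. Until Sec.\ 3.4
we work over $R=R_1$, with maximal ideal $\fm$.

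\subsection{Choice of the teeth}

There is a non-empty sequence of blow-ups of closed points $Y\to\Spec R$ on
which the given point becomes a morphism to $\sX$. So we have a line bundle
$\sL$ on $Y$ and a nowhere vanishing section $v$ of $\sL^{\oplus N}$ with
$f(v)=0$. Put
$$
\sE=\ker\Big(J(v)\colon\sL^{\oplus N}\to\bigoplus_j\sL^{\otimes\deg f_j}\Big).
$$
This sheaf is reflexive, hence locally free. We speak of zeros and teeth with
coefficients in $\sL^{\oplus N}$, and trivialize $\sL$ whenever we apply
Lemma 1.6 or Proposition 2.2. By (\ref{cone}) and Lemma 1.6(1), over each local
ring of $Y$ there is a matrix $M$ such that
\begin{equation}\label{proj}
\delta^h-MJ(v)\quad\mbox{maps}\quad\sL^{\oplus N}\quad\mbox{into}\quad\sE .
\end{equation}

The closed fiber $Z$ of $Y$ is a projective curve contained in $\{\delta=0\}$.
At all but finitely many closed points $Q\in Z$ there are regular parameters
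$x,z$ such that $\delta$ is a unit times a power of $x$. Call these points
{\it general}, and fix such parameters at each of them. Since $R$ is complete,
the branch $\{z=0\}$ through $Q$ is a divisor $D_Q\subset Y$ which is finite
over $R$ and meets $Z$ only at $Q$. Its ring $\Lambda_Q=\sO_{Y,Q}/(z)$ is a
complete discrete valuation ring. Let $\bar v$ be the restriction of $v$ to
$D_Q$, and let
$$
\partial_Q\colon\sE(D_Q)|_{D_Q}\to H^1(Y,\sE)
$$
be the connecting map.

\begin{lemma}
The images of the maps $\partial_Q$, for general $Q$ outside any given finite
set, generate $H^1(Y,\sE)$.
\end{lemma}

\proof It suffices to show that $H^1(\sE(\sum D_Q))=0$ if the sum has enough
distinct points on each component of $Z$. The bundle $\sE$ is a quotient of a
sum of line bundles, and $H^2$ vanishes on $Y$. So it suffices to prove
$H^1(Y,\sG)=0$ for a line bundle $\sG$ of large degree on each component of $Z$.
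For such a bundle $H^1(Z,\sG|_Z)=0$. Each $\fm^n\sG/\fm^{n+1}\sG$ is a quotient
of a sum of copies of $\sG|_Z$, so its $H^1$ vanishes too. Now apply the theorem
on formal functions. \qed

The module $\sE|_{D_Q}$ is contained in $\ker J(\bar v)$, and by (\ref{proj}) it
contains $\delta^h\ker J(\bar v)$. It also contains $\bar v$. So for a tooth
$\Phi$ at $\bar v$ we may put
$$
G(Q,\Phi)=\partial_Q\big(z^{-1}(\Lambda_Q\bar v+\Lambda_Q\delta^h\Phi'(0))\big)
\subset H^1(Y,\sE).
$$

\begin{proposition}
There are finitely many distinct general points $Q_j$, and one $h$-good tooth
$\Phi_j$ at $v|_{D_{Q_j}}$ for each $j$, such that
$$
\delta^{2h}H^1(Y,\sE)\subset\sum_jG(Q_j,\Phi_j).
$$
\end{proposition}

\proof The $R$-module $H^1(Y,\sE)$ is Noetherian. Choose the points and the
teeth so that $G=\sum_jG(Q_j,\Phi_j)$ is maximal. Let $Q$ be any further general
point. By maximality $G(Q,\Phi)\subset G$ for every $h$-good tooth $\Phi$ at
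$v|_{D_Q}$. By Proposition 2.2, $G$ contains $\delta^{2h}$ times the image of
$\partial_Q$. We conclude by Lemma 3.1. \qed

\subsection{Spreading out the teeth}

Let $(x_j,z_j)$ be the parameters at $Q_j$, with $\delta$ a unit times
$x_j^{m_j}$. Blow up $Q_j$, then the closed point of the strict transform of
$D_{Q_j}$, and so on, $(2h+1)m_j$ times in all. Doing this for every $j$ gives
$\sigma\colon Y'\to Y$. Let $D_j\cong D_{Q_j}$ be the strict transform and $P_j$
its closed point. Then
$$
\zeta_j=z_j/\delta^{2h+1}
$$
is a local equation of $D_j$ at $P_j$. On the $i$-th exceptional curve $x_j$ has
order $1$ and $z_j$ has order $i$. Therefore, over a neighbourhood of $Q_j$, the
only pole of $1/\zeta_j$ is $D_j$.

We have $H^1(Y',\sigma^*\sE)=H^1(Y,\sE)$. Let $\partial_j$ be the connecting map
for $\sigma^*\sE$ and $D_j$. For $\xi\in\sE_{Q_j}$ we have
$$
\partial_j(\xi/\zeta_j)=\delta^{2h+1}\partial_{Q_j}(\xi/z_j),
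$$
because both sides are represented by the \v Cech cocycle $\xi/\zeta_j$. So
Proposition 3.2 gives
\begin{equation}\label{kill}
\delta^{4h+1}H^1(Y',\sigma^*\sE)\subset
\Big\{\sum_j\partial_j(\xi_j/\zeta_j)\ \Big|\
\xi_j\in\sE_{Q_j},\ \
\xi_j|_{D_j}\in\Lambda_{Q_j}\bar v+\Lambda_{Q_j}\Phi_j'(0)\Big\}.
\end{equation}

For a closed point $P\in Y'$ let $A_P$ be the completed local ring at $P$.

\begin{lemma}
There is an $h$-good tooth $\Psi_j$ at $v$ over $A_{P_j}$ whose restriction to
$D_j$ is $\Phi_j$.
\end{lemma}

\proof Lift the non-constant coefficients of $\Phi_j$ to $\sO_{Y,Q_j}$, and take
$v$ as constant term. The equations of a tooth, and the condition
$\delta^h\in H_n$, hold modulo $z_j=\delta^{2h+1}\zeta_j$. So Lemma 1.6(2)
applies in $A_{P_j}$. It gives an exact tooth congruent to the lift modulo
$\delta^{h+1}\zeta_j$. \qed

\subsection{The patches}

Let $Y'_n\subset Y'$ be the one-dimensional Cohen--Macaulay scheme
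$\{\delta^n=0\}$. Choose a finite set $S$ of closed points which contains the
$P_j$ and meets every component of $Y'_1$. Then $U=Y'_1\setminus S$ is affine.
After enlarging $S$ we may assume that $\sL$ is trivial on $U$. Put
$$
A_U=\varprojlim\Gamma(U,\sO_{Y'_n}).
$$
For $P\in S$ let $A_P^\circ$ be the $\delta$-adic completion of $A_P[1/g]$,
where $(\delta,g)$ is a system of parameters. Thus $A_P^\circ/\delta^n$ is the
total ring of fractions of $A_P/\delta^n$. The rings $A_U$, $A_P$, $A_P^\circ$
are $\delta$-adically complete, and $\delta$ is a non-zero-divisor in each.
There are natural maps $A_U\to A_P^\circ\leftarrow A_P$, and $\zeta_j$ is a unit
in $A_{P_j}^\circ$.

For a vector bundle $\sG$ on $Y'$, the groups $H^0(Y'_n,\sG)$ and
$H^1(Y'_n,\sG)$ are the kernel and the cokernel of
\begin{equation}\label{cech}
\sG(A_U/\delta^n)\oplus\bigoplus_{P\in S}\sG(A_P/\delta^n)\longrightarrow
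\bigoplus_{P\in S}\sG(A_P^\circ/\delta^n),\qquad
(\xi_U,\xi_P)\mapsto(\xi_U-\xi_P).
\end{equation}
Indeed, these groups are computed by the map from sections over $U$ to principal
parts at $S$, and principal parts are not changed by completion.

\subsection{The model over the second ring}

The isomorphism $R_1/\delta^c\cong R_2/\delta^c$ lifts through the blow-ups.
Indeed, suppose that the subschemes $\{\delta^c=0\}$ of two regular surfaces are
identified. As $c\geq2$, regular parameters $x,z$ at a closed point of the first
subscheme correspond to regular parameters on the second surface. Near the point
each blow-up is the subscheme $\{xT_1=zT_0\}$ of a relative $\bP^1$. So the
subschemes $\{\delta^c=0\}$ of the two blow-ups are identified, together with
the bundles $\sO(1)$.

By induction we get a regular scheme $Y''$, projective and birational over
$R_2$, and an isomorphism of $B$-schemes
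$$
Y'_c\cong Y''_c .
$$
The bundle $\sL$ is a product of powers of the bundles $\sO(1)$, so it has a
counterpart on $Y''$, again denoted $\sL$. Using the same $S$ and $U$ we obtain
patch rings $\tilde A_U$, $\tilde A_P$, $\tilde A_P^\circ$ on $Y''$. Modulo
$\delta^c$ they are identified with $A_U$, $A_P$, $A_P^\circ$, compatibly with
the maps between them. So for $n\leq c$ a congruence modulo $\delta^n$ makes
sense between objects on $Y'$ and objects on $Y''$.

Finally lift $\zeta_j\bmod\delta^c$ to $\sO_{Y'',P_j}$. The lift, again denoted
$\zeta_j$, defines a divisor $\tilde D_j\subset Y''$ which meets $Y''_1$ only at
$P_j$.

\section{Existence of sections}

We now produce a zero of $f$ over $K_2$. It will be a section of
$\sL^{\oplus N}$ on $Y''$ with poles along the $\tilde D_j$. By a {\it vector}
over one of the patch rings we mean a section of $\sL^{\oplus N}$ over that
ring.

\subsection{The linearized gluing problem}

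\begin{proposition}
For each $P\in S$ let $\gamma_P$ be a vector over $\tilde A_P^\circ$ with
$J(v)\gamma_P\equiv0\bmod\delta^a$. Then there are vectors $\xi_U$ over
$\tilde A_U$ and $\xi_P$ over $\tilde A_P$, killed by $J(v)$ modulo $\delta^a$,
and elements $\varepsilon_j,\eta_j\in\tilde A_{P_j}$, such that
$$
\delta^b\gamma_P\equiv\xi_U-\xi_P-\tau_P\pmod{\delta^{b+1}} .
$$
Here $\tau_{P_j}=(\varepsilon_j\Psi_j'(0)+\eta_jv)/\zeta_j$, and $\tau_P=0$ at
the other points of $S$.
\end{proposition}

\proof The statement involves only congruences modulo powers $\delta^n$ with
$n\leq c$. So we may prove it on $Y'$ instead of $Y''$. By (\ref{proj}),
$$
\gamma'_P=(\delta^h-MJ(v))\gamma_P
$$
comes from a section of $\sigma^*\sE$ over $A_P^\circ$, and
$\gamma_P'\equiv\delta^h\gamma_P\bmod\delta^a$. By (\ref{cech}) the family
$(\gamma'_P)$ defines a class in $H^1(Y'_{b+1},\sigma^*\sE)$. This group is a
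quotient of $H^1(Y',\sigma^*\sE)$, since $H^2$ vanishes. In it the class
$\partial_j(\xi/\zeta_j)$ is represented, up to sign, by the family equal to
$\xi/\zeta_j$ at $P_j$ and to $0$ elsewhere.

Hence (\ref{kill}) gives sections $\xi_U,\xi_P$ of $\sigma^*\sE$, and elements
$\xi_j$ as in (\ref{kill}), such that
$$
\delta^{4h+1}\gamma_P'\equiv\xi_U-\xi_P-\xi_j/\zeta_j\pmod{\delta^{b+1}},
$$
where the last term is present only for $P=P_j$. The left side is congruent to
$\delta^b\gamma_P$, because $a>h$. By Lemma 3.3 we can write
$$
\xi_j=\varepsilon_j\Psi_j'(0)+\eta_jv+\zeta_j\xi_j'
$$
over $A_{P_j}$. The matrix $J(v)$ kills $\xi_j$, $\Psi_j'(0)$ and $v$, so it
kills $\xi_j'$. It remains to add $\xi'_j$ to $\xi_{P_j}$. \qed

\subsection{Successive approximation}

An {\it approximate section} consists of
\begin{itemize}
\item zeros $u_U$ and $u_P$ $(P\in S)$ of $f$ over $\tilde A_U$ and
$\tilde A_P$, congruent to $v$ modulo $\delta^a$;
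\item for each $j$, a tooth $\Theta_j$ at $u_{P_j}$ over $\tilde A_{P_j}$, of the
same length as $\Psi_j$ and congruent to $\Psi_j$ modulo $\delta^a$;
\item for each $j$, two elements $\lambda_j,\mu_j\in\delta^a\tilde A_{P_j}$.
\end{itemize}
Since $a>h$, we have $\delta^h\in H(u_U)$ and $\delta^h\in H(u_P)$, and the
$\Theta_j$ are $h$-good. Put
$$
w_{P_j}=\Big(1+\frac{\mu_j}{\zeta_j}\Big)\,
\Theta_j\Big(\frac{\lambda_j}{\zeta_j}\Big),
$$
and $w_P=u_P$ at the other points of $S$. Each $w_P$ is an exact zero of $f$,
and $w_{P_j}$ has a pole of order at most $h+1$ along $\tilde D_j$. We say that
the approximate section has {\it precision $n$} if
$$
w_P\equiv u_U\pmod{\delta^n\tilde A_P^\circ}\qquad\mbox{for all }P\in S.
$$

\begin{lemma}
There is an approximate section of precision $c-h$.
\end{lemma}

\proof Lift $v\bmod\delta^c$ to the rings $\tilde A_U$ and $\tilde A_P$. Lemma
1.6(2) gives exact zeros $u_U,u_P\equiv v\bmod\delta^{c-h}$. Applied to a lift of
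the non-constant coefficients of $\Psi_j$, it then gives teeth $\Theta_j$ at
$u_{P_j}$ with $\Theta_j\equiv\Psi_j\bmod\delta^{c-2h}$. Take
$\lambda_j=\mu_j=0$, and note that $c-2h\geq a$. \qed

\begin{lemma}
Every approximate section of precision $n\geq c-h$ is congruent modulo
$\delta^{n-b-h}$ to one of precision $n+1$.
\end{lemma}

\proof Put $l=n-b$. By (\ref{const}),
$$
l\geq a+h,\qquad l+a-h=n+1 .
$$
Write $w_P-u_U=\delta^n\gamma_P$. Both $w_P$ and $u_U$ are zeros of $f$, so
Taylor's formula gives $J(u_U)\gamma_P\equiv0\bmod\delta^n$. Hence
$J(v)\gamma_P\equiv0\bmod\delta^a$. Take $\xi_U,\xi_P,\varepsilon_j,\eta_j$ from
Proposition 4.1.

Let $*$ stand for $U$ or $P$. Then
$f(u_*+\delta^l\xi_*)\equiv0\bmod\delta^{l+a}$. By Lemma 1.6(2) there is an exact
zero
$$
u_*^+\equiv u_*+\delta^l\xi_*\pmod{\delta^{n+1}} .
$$
The non-constant coefficients of $\Theta_j$ satisfy the equations of a tooth at
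$u^+_{P_j}$ modulo $\delta^l$. So the same lemma gives a tooth $\Theta_j^+$ at
$u_{P_j}^+$ with $\Theta_j^+\equiv\Theta_j\bmod\delta^{l-h}$. Finally put
$$
\lambda_j^+=\lambda_j+\delta^l\varepsilon_j,\qquad
\mu_j^+=\mu_j+\delta^l\eta_j .
$$
All the changes are divisible by $\delta^{l-h}$, and $l-h\geq a$. So the new data
form an approximate section.

We compute its precision at $P=P_j$, dropping the index $j$. Let $Z_i$ and
$Z_i^+$ be the coefficients of $\Theta$ and $\Theta^+$. Then
\begin{multline*}
\Theta^+(\lambda^+/\zeta)-\Theta(\lambda/\zeta)=(u_P^+-u_P)
+\sum_{i\geq1}(Z_i^+-Z_i)(\lambda^+/\zeta)^i\\
+\sum_{i\geq1}Z_i\big((\lambda^+/\zeta)^i-(\lambda/\zeta)^i\big).
\end{multline*}
In $\tilde A_P^\circ$ the first sum is divisible by
$\delta^{l-h+a}=\delta^{n+1}$. In the second sum the terms with $i\geq2$ are
divisible by $\delta^{l+a}$, and the term $i=1$ is congruent to
$\delta^l\varepsilon\Psi'(0)/\zeta$ modulo $\delta^{l+a}$. Moreover
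$1+\mu/\zeta\equiv1$ and $\Theta(\lambda/\zeta)\equiv v$ modulo $\delta^a$.
Therefore
$$
w_P^+\equiv w_P+\delta^l(\xi_P+\tau_P)\pmod{\delta^{n+1}} .
$$
This holds at the other points of $S$ as well, with $\tau_P=0$. Hence
$$
w_P^+-u_U^+\equiv\delta^l(\delta^b\gamma_P+\xi_P+\tau_P-\xi_U)\equiv0
\pmod{\delta^{n+1}} .
$$
\qed

\subsection{End of the proof of Theorem 1.2}

Lemmas 4.2 and 4.3 give a $\delta$-adically convergent sequence of approximate
sections. Its limit is an approximate section with $w_P=u_U$ over
$\tilde A_P^\circ$ for all $P\in S$. Put
$$
\sG=\sL\Big((h+1)\sum_j\tilde D_j\Big)^{\oplus N}.
$$
By (\ref{cech}) for $Y''$, the vectors $u_U$ and $w_P$ glue to a compatible
system of sections of $\sG$ on the schemes $Y''_n$. The ring $R_2$ is
$\delta$-adically complete and $Y''$ is projective over it. By the theorem on
formal functions the system comes from a section $u\in H^0(Y'',\sG)$.

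The sections $f_i(u)$ vanish on every $Y''_n$, so they are zero by the same
theorem. On the other hand $u\neq0$, since $u\equiv v\bmod\delta$ on $U$. At the
generic point of $Y''$ we obtain a $K_2$-point of $X_{\alpha_2}$. This proves
Theorem 1.2. \qed

\section{Fibrations over formal surfaces}

The applications with a single ring rest on

\begin{proposition}
Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and
fraction field $F$. Let $B\subset R=O[[y]]$ be a finitely generated algebra over
a Noetherian subring $k$ of $O$, and let $\delta\in R\setminus\pi R$. For every
$c$ there is a $k$-homomorphism $\beta\colon B\to R$, congruent to the inclusion
modulo $\delta^c$, whose image lies in a finite extension of $F(y)$.
\end{proposition}

\proof By Weierstrass preparation $\delta$ is a unit times a polynomial
$q\in O[y]$. Write $B=k[Z]/(g)$, and let $t$ be the zero of $g$ in $R$ given by
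the inclusion. By Weierstrass division $t\equiv t_0\bmod q^c$, where $t_0$ has
entries in $O[y]$. So the system $g(t_0+q^cW)=0$, which has coefficients in
$O[y]$, has a solution $W$ in $R$. By Artin's approximation theorem
[Ar69, Theorem 1.10] it has a solution in the henselization of $O[y]$ at
$(\pi,y)$. This is a subring of $R$ which is algebraic over $O[y]$. \qed

If $R=k[[x,y]]$ and $\delta\neq0$, then $x'=x+y^j$ does not divide $\delta$ for
$j\gg0$, and $R=k[[x']][[y]]$. So in this case Proposition 5.1 always applies
after a change of coordinates. Below we spread out SRC varieties, using that the
SRC property is open in smooth projective families [Ko96, IV.3.11].

\medskip
\noindent{\bf Proof} {\it of Theorem 1.3.} Put $R=k[[x,y]]$ and $K_0=\Frac R$.
Let $t\in T(K)$, and let $X$ be the Weil restriction of ${\cal Y}_t$ from $K$ to
$K_0$. Geometrically $X$ is a product of conjugates of ${\cal Y}_t$, so it is
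SRC. We must show that $X(K_0)\neq\emptyset$.

Choose a finitely generated $k$-algebra $B\subset R$ and a non-zero
$\Delta\in B\cap\fm$ such that all these data are defined over $B[1/\Delta]$.
That is, $K$ comes from a finite \'etale $B[1/\Delta]$-algebra $B'$, the point
$t$ comes from $T(B')$, and the Weil restriction of ${\cal Y}_{B'}$ is a family
$\sX$ as in Sec.\ 1.1. Let $c$ be its constant.

After a change of coordinates, Proposition 5.1 gives $\beta\colon B\to R$ which
is congruent to the inclusion modulo $\Delta^c$, and takes values in a finite
extension $L\subset K_0$ of $k((x))(y)$. Note that $\beta(\Delta)$ is a unit
times $\Delta$. The algebra $B'\otimes_{B,\beta}L$ is a product of finite
extensions of $k((x))(y)$. By the hypothesis, $\sX\otimes_{B,\beta}L$ has an
$L$-point. Now apply Theorem 1.2 with $R_1=R_2=R$ to $\beta$ and the inclusion.
\qed

\noindent{\bf Proof} {\it of Corollary 1.4.} The hypothesis says that $X$ extends
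to a smooth projective scheme with SRC fibers over the localization of $O[[y]]$
at $(\pi)$. So $X$ comes from a family $(B,\Delta,f)$ with $B\subset O[[y]]$
finitely generated over $O$ and $\Delta\notin(\pi)$. Adjoining $y$ to $B$ and
multiplying $\Delta$ by $y$, we may assume that $\Delta$ is not a unit of
$O[[y]]$.

Take $\beta$ from Proposition 5.1, with values in a finite extension
$L\subset\Frac O[[y]]$ of $F(y)$. By [GHS03] and [dJS03], an SRC variety over the
function field of a curve over an algebraically closed field has a rational
point. So $\sX\otimes_{B,\beta}L$ has a point over $LF'$ for some finite
extension $F'/F$. Let $O'$ be the ring of integers of $F'$, and apply Theorem 1.2
with $R_1=R_2=O'[[y]]$. The last assertion of the corollary follows from the
remark after Proposition 5.1. \qed

\noindent{\bf Proof} {\it of Corollary 1.5.} Let $W$ be the ring of Witt vectors
of $k$. Consider a homomorphism $B\to W[[x,y]]$ such that the image $d$ of
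$\Delta$ is a non-unit which is not divisible by $p$. Let $e\in W[[x,y]]$. The
rings
$$
R_1=W[[x,y]]/(p),\qquad R_2=W[[x,y]]/(p-d^ce)
$$
are complete and regular of dimension two, and their quotients by $d^c$ are the
same $B$-algebra. By Theorem 1.2 it suffices to show that every $\alpha$ in (1)
or (2) occurs in such a pair, with $R_2$ of characteristic $0$.

In case (1), lift $\alpha$ to $W[[x,y]]$, which is possible since $B$ is a
polynomial ring, and take $e=1$. The ring $R_2/p$ has dimension one, so $R_2$
has characteristic $0$.

In case (2), choose a surjection $W[[x,y]]\to R$ and lift $\alpha$. Let $e$ be a
lift of $p/\delta^c$. The element $p-d^ce$ lies in the kernel of the surjection,
and it is a regular parameter of $W[[x,y]]$ because $c\geq2$. So it generates the
kernel, and $R=R_2$. Finally $p$ does not divide $d$, since
$k[[x,y]]/(d^c)=R/\delta^c$ has dimension one. \qed

\end{document}
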